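\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{center}
{\LARGE \bf Partition functions and isomorphisms between holomorphic vertex algebras} \par \bigskip
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

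\noindent
\textbf{Abstract.} We show that a holomorphic vertex operator algebra is determined by its partition function in a single genus, which depends only on the central charge.

\section{Introduction}

This note solves the reconstruction problem of Friedan and Shenker for holomorphic vertex operator algebras. We call a vertex operator algebra $V \neq \C$ holomorphic if it is of CFT type, $C_2$-cofinite and rational, and is its own unique irreducible module. Unitarity is not assumed. The central charge $c$ of such an algebra is a positive multiple of $8$.

The character of $V$ is the first in a sequence of invariants $Z_g(V)$, its partition functions in genus $g \geq 1$. The character alone does not determine $V$, as the two lattice vertex algebras with $c=16$ show. Friedan and Shenker proposed that a conformal field theory can be recovered from its partition functions in all genera \cite{FS}. Our main result is a uniform version of this statement.

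\begin{thm}\label{thm:main}
For each $c$ there is an integer $g(c)$ with the following property. If $V$ and $V'$ are holomorphic of central charge $c$ and $Z_{g(c)}(V) = Z_{g(c)}(V')$, then $V \cong V'$.
\end{thm}

The proof rests on the following facts about the structure of $V$.

\begin{thm}\label{thm:structure}
Let $V$ be holomorphic of central charge $c$.
\begin{enumerate}
\item The character of $V$ lies in a finite set depending only on $c$.
\item $V$ is strongly generated in conformal weights at most $3c/8$, and $V/C_2(V)$ vanishes in weights above $7c/8$.
\item $V$ is determined by its OPE relations in weights at most $3c/4$.
\item The group $\Aut(V)$ is reductive with Lie algebra $V_1$. In particular it is finite if $V_1=0$.
\end{enumerate}
\end{thm}

Part (4) is the holomorphic case of a conjecture of Dong and Griess \cite{DG}. Along the way we obtain a converse to Zhu's theorem, namely that modular invariance of trace functions forces a self-dual vertex operator algebra to be holomorphic (Proposition \ref{prop:converse}).

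H\"ohn has conjectured that there are finitely many holomorphic vertex operator algebras of each central charge \cite{Hohn}. We do not prove this. We do show that it follows from the expectation that they are all unitary.

\begin{cor}\label{cor:finite}
If there are infinitely many holomorphic vertex operator algebras of central charge $c$ up to isomorphism, then there are uncountably many, and some of them are not unitary.
\end{cor}

Our strategy comes from the work of van Ekeren and Nakatsuka on exceptional $W$-algebras \cite{EN}. They use characters to show that generators above a small weight are redundant, so that an isomorphism can be established by comparing finitely many OPE coefficients. In our setting there are no explicit character formulas, and the valence formula for modular forms takes their place. Nor can the OPE equations be solved. Instead we show that their solutions lie in closed orbits of a product of orthogonal groups, whose invariants are coefficients of the $Z_g$.

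The reconstruction problem has been approached from several directions. Gaberdiel and Volpato \cite{GV} showed that the partition functions determine the affine symmetry of $V$, and that the two theories with $c=16$ first differ in genus $5$. Codogni \cite{Cod} studied the $Z_g$ as Teichm\"uller modular forms, and he and Carpi have investigated how far they determine a unitary theory \cite{CC}. For unitary algebras and all genera at once, the invariant theory of compact groups suffices, and we claim no priority for that special case. To our knowledge the uniform bound on the genus, the non-unitary case and Theorem \ref{thm:structure} are new. The use of complete contractions is classical, see for instance \cite{Sch}. Orders of vanishing of trace functions were related to $C_2(V)$ in \cite{Gab}. The argument of Section \ref{sec:modules} is a variant of the monodromy proof of the Verlinde formula, as developed in \cite{H05}, \cite{H08} and \cite{McR}.

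\section{Background}

\subsection{Vertex algebras}{\ }\label{sec:va}

All our vertex operator algebras are of CFT type, so $V = \bigoplus_{n \geq 0} V_n$ with $\dim V_n < \infty$ and $V_0 = \C\vac$. The conformal vector is $\omega$, and $Y(a,z) = \sum_n a_{(n)} z^{-n-1}$. We call $V$ self-dual if it carries a non degenerate invariant bilinear form, normalised by $(\vac,\vac)=1$. The form is then symmetric, $L_n$ is adjoint to $L_{-n}$, $L_1V_1=0$, and $V$ is simple \cite{FHL}, \cite{Li}. Holomorphic algebras are self-dual.

Let $V$ be self-dual and put $Q_d = V_d \cap \ker L_1$. For $n \geq 1$ there is an orthogonal decomposition $V_n = \bigoplus_{d=1}^n L_{-1}^{n-d} Q_d$. Define an operator $\beta$ on $V_n$ by
\begin{align}\label{eq:beta}
a_{(2n-1)}b = (\beta a, b)\vac.
\end{align}
On $Q_n$ we have $\beta = (-1)^n$. Differentiating two-point functions shows that $\beta$ acts on $L_{-1}^{n-d}Q_d$ by a nonzero number depending only on $n$ and $d$.

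The span of all $a_{(-2)}b$ is denoted $C_2(V)$. It is stable under $L_{-2}$, and contains $L_{-n}V$ for $n=1$ and $n \geq 3$. Homogeneous lifts of generators of the commutative algebra $V/C_2(V)$ strongly generate $V$. If $V$ is $C_2$-cofinite, then its finitely generated modules have finite length, and its irreducible modules are ordinary and $C_2$-cofinite \cite{ABD}, \cite{H09}. If $V$ is simple, a nonzero vector killed by $L_{-1}$ in a module generates a copy of $V$ \cite{Li}.

\subsection{Trace functions}{\ }\label{sec:trace}

Put $q = e^{2\pi i\tau}$ and $x = e^z$. Let $\CM = \C[E_4,E_6] = \bigoplus_k \CM_k$ be the ring of modular forms. A nonzero element of $\CM_k$ vanishes to order at most $k/12$ at $q=0$. Let $\CR = \CM[\wp,\wp']$, where $\wp(z)$ is the Weierstrass function of the lattice $2\pi i(\Z+\Z\tau)$, of weight $2$.

We recall some results of Zhu \cite{Zhu}. Write $Y[a,z] = \sum_n a[n]z^{-n-1} = Y(x^{L_0}a, x-1)$. There is an operator $R = \exp(\sum_{n \geq 1} r_nL_n)$, with $r_n \in \Q$ and $r_2 = -1/12$, such that $Y[Ra,z]Rb = RY(a,z)b$. Let $o(v)$ be the weight preserving mode of $v$, and put
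\[
Z(v) = \eta(\tau)^c \Tr_V o(v) q^{L_0-c/24} \in \C[[q]].
\]
We shall call $V$ \emph{modular} if it is self-dual, $c$ is a positive multiple of $8$, and
\begin{align}\label{eq:modular}
Z(Rv) \in \CM_{k+c/2} \quad \text{for all $k$ and all $v \in V_k$.}
\end{align}
By Zhu's theorem holomorphic algebras are modular. Zhu's recursion formulas are identities of formal series, valid without any finiteness hypothesis. For modular $V$ they give the following.
\begin{enumerate}
\item[(Z1)] $Z(\Res_w \varphi(w) Y[a,w]v) = 0$ if $\varphi$ is $1$, $\wp$ or a derivative of $\wp$.
\item[(Z2)] For $J,J' \in V_1$ the series $\eta^c\Tr_V J_0J'_0\,q^{L_0-c/24}$ is congruent modulo $\CM_{2+c/2}$ to a fixed nonzero multiple of $(J,J')E_2Z(\vac)$.
\item[(Z3)] For $a,b \in V_h$ the series $\eta^c \Tr_V Y(Rb,1)Y(x^{L_0}Ra,x)q^{L_0-c/24}$ is the expansion, in $|q|<|x|<1$, of an element of $\CR$ of weight $2h+c/2$. The Laurent series of this element at $z=0$ is $Z(Y[Ra,z]Rb)$.
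\end{enumerate}
Since $E_2$ is not modular, (Z2) shows, as in \cite{DM}, that
\begin{align}\label{eq:faithful}
\text{if $J \in V_1$ and $J_0=0$ then $J=0$.}
\end{align}

\subsection{Weight one spaces and twisted modules}{\ }\label{sec:twisted}

Let $V$ be holomorphic. Then $\Aut(V)$ is a linear algebraic group \cite{DG} and $V_1$ is a reductive Lie algebra \cite{DM}. A Cartan subalgebra $H \subset V_1$ acts semisimply on $V$, with weights in a lattice of rank $\dim H$ \cite{Mason}. Thus $\exp(H)$ is an algebraic torus in $\Aut(V)$.

Let $\gamma \in \Aut(V)$ have finite order $n$. By \cite{DLM} there is an irreducible $\gamma$-twisted module $M$, unique up to isomorphism, and its weights are rational. With suitable conventions,
\begin{align}\label{eq:twisted}
\Tr_V \gamma\, q^{L_0-c/24} \big|_{\tau \mapsto -1/\tau} = \sigma \Tr_M q^{L_0-c/24}
\end{align}
for a constant $\sigma$. In fact $\sigma = \pm 1$. Indeed $V^\gamma$ is rational and $C_2$-cofinite \cite{CM}, its $S$-matrix is symmetric \cite{H08}, and $\sigma/n$ and $1/(n\sigma)$ are transposed entries of this matrix. See \cite[Section 5]{EMS}.

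\subsection{Partition functions}{\ }

Let $V$ be self-dual. Its genus $g$ partition function, in Schottky coordinates \cite{GV}, \cite{TW}, is
\[
Z_g(V) = \sum_{v_1,\ldots,v_g} \rho_1^{|v_1|}\cdots\rho_g^{|v_g|} \big(\vac, Y(v_1,w_1)Y(v_1,z_1)\cdots Y(v_g,w_g)Y(v_g,z_g)\vac\big).
\]
Here each $v_i$ runs over a homogeneous orthonormal basis of $V$, and $|v_i|$ is its weight. We regard $Z_g$ as a power series in the $\rho_i$ whose coefficients are rational functions of the $w_i$ and $z_i$. Setting $\rho_g=0$ gives $Z_{g-1}$. The coefficients of $Z_1$ record the traces of $\beta$ on the $V_n$. These determine the numbers $\dim Q_d$ recursively, and hence the character.

\subsection{Invariant theory}{\ }\label{sec:inv}

Let a reductive group act linearly on a finite dimensional space. Distinct closed orbits are separated by invariant polynomials, and the stabiliser of a point on a closed orbit is reductive. For a product of orthogonal groups acting on a sum of tensor spaces, the invariants are generated by complete contractions. See \cite{PV}.

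We shall also use the Nullstellensatz in countably many variables: a countable system of polynomial equations over $\C$ has a solution if each finite subsystem does.

\section{Character formulas and low weight structure}

In Sections \ref{sec:chars}--\ref{sec:modules} we assume only that $V$ is modular.

\subsection{Characters of given central charge}{\ }\label{sec:chars}

We first show that
\begin{align}\label{eq:square}
(\dim Q_h)^2 \leq \dim V_{\leq 4h}.
\end{align}
Let $\xi = \sum_i a_i \otimes b_i \in Q_h \otimes Q_h$, and suppose that $\sum_i {a_i}_{(k)}b_i = 0$ whenever this vector has weight at most $4h$. For $a',b' \in Q_h$ consider
\[
P(z,w) = \big(zw(z-w)\big)^{2h} \sum_i \big(a', Y(a_i,z)Y(b_i,w)b'\big).
\]
This is a homogeneous polynomial of degree $4h$. By associativity and our hypothesis it is divisible by $(z-w)^{4h+1}$, so it vanishes. The coefficient of $z^0w^{-2h}$ in the sum is $\pm\sum_i (a',a_i)(b',b_i)$. Hence $\xi=0$, and \eqref{eq:square} follows.

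Now put $m = \lfloor c/24 \rfloor$ and $D = \max(1,\dim Q_1,\ldots,\dim Q_m)$. The form $Z(\vac) \in \CM_{c/2}$ is a linear function of its first $m+1$ coefficients. Therefore $\dim V_{\leq 4m} \leq CD$ for a constant $C$ depending only on $c$. By \eqref{eq:square} we get $D^2 \leq CD$. So $D$ is bounded in terms of $c$, which proves part (1) of Theorem \ref{thm:structure}.

\subsection{Strong generators}{\ }\label{sec:gens}

\begin{lem}\label{lem:vanish}
Let $a \in V_h$ be orthogonal to $C_2(V)$. If $n+m<h$, then the mode of $a$ which maps $V_n$ to $V_m$ is zero.
\end{lem}
\begin{proof}
Let $v \in V_n$ and $u \in V_m$. By skew-symmetry and invariance of the form, $(u,a_{(k)}v)$ is a linear combination of terms $((L_1^iv)_{(r)}L_1^ju, a)$. Such a term vanishes unless $n-i+m-j-r-1=h$. This forces $r \leq -2$, and then the first argument lies in $C_2(V)$.
\end{proof}

\begin{prop}\label{prop:C2}
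We have $V_h \subset C_2(V)+L_{-2}V$ for $h>3c/8$, and $L_{-2}^s\vac \in C_2(V)$ for $s>c/4$.
\end{prop}
\begin{proof}
Suppose that $0 \neq a \in V_h$ is orthogonal to $C_2(V)+L_{-2}V$. Then $a$ is primary, so $Ra=a$. Choose $b \in V_h$ with $(a,b) \neq 0$, and let $F \in \CR$ be the function in (Z3). For generic $\tau$ it has a pole of order $2h$ at $z=0$, and so it has exactly $2h$ zeros modulo the lattice.

Put $y=q/x$. Then
\[
F = \prod_{j \geq 1}(1-q^j)^c \sum_{m,n \geq 0} f_{mn}x^my^n,
\]
where $f_{mn}$ is the trace of a composite $V_n \to V_m \to V_n$ whose first factor is a mode of $a$. By Lemma \ref{lem:vanish}, every monomial in $x$ and $y$ occurring in $F$ has degree at least $h$. The same holds for each derivative $\partial_z^kF$.

The product of the values of $\partial_z^kF$ at the three half periods is a modular form of weight $3(2h+k+c/2)$. At two of the half periods we have $x=y=\pm q^{1/2}$, and the value is $O(q^{h/2})$. At the third we have $x=-1$, and the value is holomorphic at $q=0$. So the product is $O(q^h)$, and it must vanish if $k<2h-c/2$. Since $SL_2(\Z)$ permutes the half periods transitively, all three factors then vanish. Thus $F$ has at least $3(2h-c/2)$ zeros, and $h \leq 3c/8$.

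For the second assertion, suppose that $a \in V_{2s}$ is orthogonal to $C_2(V)$ and that $(a,L_{-2}^s\vac) \neq 0$. The operator $L_2$ preserves $C_2(V)^\perp$, and the other $L_n$ with $n \geq 1$ kill it. Hence $R$ acts on this space as $e^{-L_2/12}$. For an indeterminate $t$ we therefore have
\[
\sum_k \frac{t^k}{12^kk!}Z(RL_2^ka) = \sum_k \frac{(t-1)^k}{12^kk!}Z(L_2^ka).
\]
By \eqref{eq:modular} the left hand side is $P(t,E_4,E_6)$ for a polynomial $P$, homogeneous of weight $2s+c/2$ when $t$ is given weight $2$. The coefficient of $t^s$ is a nonzero multiple of $Z(\vac)$, so $P \neq 0$. By Lemma \ref{lem:vanish} we have $Z(L_2^ka) = O(q^{s-k})$, so the right hand side lies in the ideal $(q,t-1)^s$.

The map $(q,t) \mapsto (E_4/t^2,E_6/t^3)$ has Jacobian $240\cdot(-3)-(-2)(-504) \neq 0$ at $(0,1)$. Hence the nonzero polynomial $P(1,\cdot,\cdot)$ vanishes to order at least $s$ at the point $(1,1)$. Its total degree is at most $(2s+c/2)/4$. This gives $s \leq c/4$.
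\end{proof}

Thus $V/C_2(V)$ is spanned by products $\omega^s v$ with $s \leq c/4$ and $v$ of weight at most $3c/8$. Since $3c/8 \geq 2$, part (2) of Theorem \ref{thm:structure} follows. We have also shown that every modular $V$ is $C_2$-cofinite.

\subsection{Modules}{\ }\label{sec:modules}

\begin{prop}\label{prop:converse}
Every modular vertex operator algebra is holomorphic.
\end{prop}
\begin{proof}
Let $M$ be an irreducible module of lowest weight $h$, with contragredient $M'$. Let $\CE$ be the intertwining operator of type $\binom{V}{M\,M'}$ obtained from the action on $M$ by skew-symmetry and adjunction \cite{FHL}. For $m \in M$ and $m' \in M'$ consider the formal series in $z$
\[
G(m,m') = Z\big(\CE(x^{L_0}m,x-1)m'\big).
\]
Say that $G(m,m')$ has weight $w$ if $m$ and $m'$ are images under $R$ of homogeneous vectors whose weights add up to $w$. In this case \eqref{eq:modular} gives
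\begin{align}\label{eq:G}
G(m,m') = \sum_{k \geq 0} f_k(\tau)z^{k-w}, \qquad f_k \in \CM_{k+c/2}.
\end{align}

\emph{Step 1: convergence.} We follow \cite{H05}. Apply (Z1) to $v = \CE(x^{L_0}m,x-1)m'$, taking for $\varphi$ the function $\wp$ and its translate by $z$, the latter expanded in powers of $z$. By the Jacobi identity, the resulting relations express $G(m,a[-2]m')$ and $G(a[-2]m,m')$ as $\CR$-linear combinations of series of lower weight. Since $M$ and $M'$ are $C_2$-cofinite, the $\CR$-module spanned by all the $G(m,m')$ has finitely many generators $g_i$, of weights $w_i$ say.

This module is stable under $\partial_z$. So $\partial_z g_i = \sum_j r_{ij}g_j$ with $r_{ij} \in \CR$ of weight $w_i+1-w_j$. An element of $\CR$ of weight $k$ has a pole of order at most $k$ at $z=0$, and its coefficient of $z^{-k}$ is constant. Hence the power series $z^{w_i}g_i$ solve a system with a regular singularity at $z=0$, whose residue is independent of $q$. They therefore converge for small $z$, locally uniformly in $|q|<1$. Moreover $G(m,m')$ continues analytically along every path that avoids the lattice.

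\emph{Step 2: the $q$-expansion.} Write $G(m,m') = \prod_j(1-q^j)^c\sum_n G_nq^n$, and let $m \in M_{h+k}$. By skew-symmetry, $G_n$ is a finite sum of terms
\[
x^{h+k}\big(u, Y(v,t)\CE(m,s)m'\big)\Big|_{t=-1,\ s=x-1}, \qquad v \in V_n, \quad u \in V_{\leq n}.
\]
By the Jacobi identity, the matrix element here is $s^{-2h}$ times a rational function with poles only along $t=0$, $s=0$ and $t=s$. The pole along $t=s$ has order at most $n+k$. As $s \to \infty$ the matrix element is $O(s^{n-2h-k})$. So $G_n$ is $x^h(x-1)^{-2h}$ times a rational function of $x$, with
\[
G_n = O(x^{h-n}) \text{ at } x=0, \qquad G_n = O(x^{n-h}) \text{ at } x=\infty.
\]
The differential equations of Step 1 are holomorphic in the region $|q|<|x|<|q|^{-1}$, $x \neq 1$, including at $q=0$. So the $q$-expansion converges throughout this region. Consequently there are holomorphic functions $A$ and $A'$ on the unit bidisc such that branches of $G(m,m')$ are given by
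\begin{align}\label{eq:strips}
x^hA(x,q/x) \ \text{ for } |q|<|x|<1, \qquad x^{-h}A'(1/x,qx) \ \text{ for } 1<|x|<|q|^{-1}.
\end{align}

\emph{Step 3: monodromy.} By Step 2, continuation from $z$ to $z+2\pi i$ within this region multiplies every $G(m,m')$ by one and the same power of $e^{2\pi ih}$. By \eqref{eq:G}, the substitution $(z,\tau) \mapsto (z/\tau,-1/\tau)$ multiplies a series of weight $w$ by a factor independent of $z$. Hence the same statement holds for continuation from $z$ to $z+2\pi i\tau$. These two loops generate the fundamental group of the punctured torus, so all branches of $G(m,m')$ on it agree up to powers of $e^{2\pi ih}$. By continuity these factors do not vary with $\tau$.

Now compare the first expression in \eqref{eq:strips} at $x=q^{1/2}$ with the second at $x=q^{-1/2}$. We find that $A(x,x)$ is a nonzero constant multiple of $A'(x,x)$.

Take $m \in M_h$ and $m' \in M'_{h+1}$. Up to a nonzero constant,
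\[
G_0 = \langle L_{-1}m,m'\rangle\, x^h(x-1)^{-2h-1}.
\]
Therefore $A'(0,0)=0$, while $A(0,0)$ is a nonzero multiple of $\langle L_{-1}m,m'\rangle$. As $m'$ is arbitrary, $L_{-1}m=0$, and so $M \cong V$.

\emph{Step 4: extensions.} Finitely generated modules have finite length, so it remains to split an extension $0 \to V \to E \to V \to 0$. Lift $\vac$ to a vector $v \in E$ of generalised weight $0$, and put $J = L_{-1}v \in V_1$. For $a \in V$ we have $a_{(0)}v \in V$, and so $a_{(0)}J = L_{-1}a_{(0)}v \in L_{-1}V$. By skew-symmetry $J_0V \subset L_{-1}V$. Since $J_0$ commutes with $L_{\pm1}$, it kills each $Q_d$ and hence all of $V$. By \eqref{eq:faithful} we get $J=0$, and $v$ generates a complement.
\end{proof}

\subsection{Automorphisms}{\ }

\begin{prop}\label{prop:inner}
If $V$ is holomorphic and $\Aut(V)$ is reductive, then the Lie algebra of $\Aut(V)$ is $V_1$.
\end{prop}
\begin{proof}
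By \eqref{eq:faithful}, $V_1$ is an ideal of this Lie algebra, and a complementary ideal acts trivially on $V_1$. The subgroup of $\Aut(V)$ acting trivially on $V_1$ is normal, hence reductive. It suffices to prove that the Lie algebra of a maximal torus of this subgroup lies in $V_1$. So let $D$ be a semisimple derivation with integer eigenvalues and with $DV_1=0$. We must show that $D \in V_1$.

Put $\gamma_n = e^{2\pi iD/n}$, and let $M$ be the corresponding twisted module. Take $\tau = it$ with $t>0$ and let $n \to \infty$. By dominated convergence, the left hand side of \eqref{eq:twisted} tends to $\Tr_V q^{L_0-c/24}$, this function being invariant under $\tau \mapsto -1/\tau$. Hence $\sigma=1$ for large $n$, and the Laplace transform of the spectral measure of $L_0$ on $M$ converges to that of $L_0$ on $V$. So the measures converge weakly after multiplication by $e^{-L_0}$. The multiplicities are integers. For large $n$ it follows that $M$ has a one-dimensional lowest weight space $\C v$, of weight $\rho<1/2$, and that exactly $1+\dim V_1$ of its weights, counted with multiplicity, are less than $3/2$.

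Write $J_1J' = \langle J,J'\rangle\vac$ for $J,J' \in V_1$. The Lie algebra $V_1$ acts on $v$ by a character, so $J_0v = \langle\la,J\rangle v$ for some $\la$ in its centre $\mathfrak z$. Then $J_1J'_{-1}v = \langle J,J'\rangle v$. So the vectors $J'_{-1}v$ span a space of dimension $\dim V_1$, which must be all of $M_{\rho+1}$. Since $J_1L_{-1}v = J_0v$, we conclude that
\[
L_{-1}v = \la_{-1}v.
\]

Let $a \in V$ be an eigenvector of $D$ which is killed by the positive modes of $\mathfrak z$, and which satisfies $\la_0a = \ell a$. Then
\[
(L_{-1}-\la_{-1})Y(a,z)v = (\partial_z-\ell/z)Y(a,z)v.
\]
As $V$ is simple, $Y(a,z)v \neq 0$, and the equation shows that its lowest power of $z$ is $z^\ell$. Therefore $\gamma_n$ agrees on $a$ with $e^{\pm2\pi i\la_0}$, the sign being fixed by our conventions. Such vectors $a$ generate $V$ under the Heisenberg algebra of $\mathfrak z$, so the two automorphisms coincide. Thus $\gamma_n$ lies in the algebraic torus $\exp(H)$ of Section \ref{sec:twisted} for all large $n$. These elements are Zariski dense in $\exp(\C D)$, and so $D \in H$.
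\end{proof}

\section{Isomorphisms}

We now combine the results above with the invariant theory of OPE coefficients. Throughout, $N=3c/8$ and $K \geq 2N$.

\subsection{OPE relations in low weight}{\ }

The next lemma is the precise form of part (3) of Theorem \ref{thm:structure}.

\begin{lem}\label{lem:trunc}
Let $V$ and $V'$ be holomorphic of central charge $c$. Let $\phi : V_{\leq K} \to V'_{\leq K}$ be a graded linear isomorphism which respects $\vac$, $\omega$, and every product $a_{(k)}b$ for which $a$, $b$ and $a_{(k)}b$ have weight at most $K$. Then $\phi$ extends uniquely to an isomorphism $V \to V'$.
\end{lem}
\begin{proof}
Let $S \subset V \oplus V'$ be the graph of $\phi$ in weights $1,\ldots,N$. Let $U$ be the span of the monomials in negative modes of elements of $S$, applied to $(\vac,\vac)$. By Section \ref{sec:gens}, $U$ surjects onto $V$ and onto $V'$, and $U_{\leq K}$ is the graph of $\phi$.

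For homogeneous $s,s' \in S$ and $k \geq 0$, the vector $s_{(k)}s'$ has weight less than $|s|+|s'| \leq K$. It therefore lies in $U$, and is a sum of monomials whose generators have total weight less than $|s|+|s'|$. By the commutator formula and induction on the total weight of the generators in a monomial, $U$ is stable under all modes of $S$. So $U$ is a vertex subalgebra.

The intersections of $U$ with $V \oplus 0$ and $0 \oplus V'$ are graded ideals of $V$ and $V'$ not containing the vacuum. They vanish by simplicity. Hence $U$ is the graph of an isomorphism. Uniqueness holds because $V_{\leq K}$ generates $V$.
\end{proof}

\subsection{The variety of OPE structures}{\ }\label{sec:X}

Fix $c$ and one of the finitely many possible characters. Fix spaces $V_n$ of the corresponding dimensions, each with an orthonormal basis, the basis of $V_0$ being $\vac$. A self-dual vertex operator algebra structure on $\bigoplus_n V_n$ with this form is described by the vector $\omega$ and the trilinear forms
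\[
\mu_{nij}(a,b,b') = (a,b_{(i+j-n-1)}b'), \qquad a \in V_n,\ b \in V_i,\ b' \in V_j.
\]
Let $W$ be the space of all collections $(\omega,\mu)$, and let $X \subset W$ be the set of modular structures of central charge $c$.

The vertex operator algebra axioms and invariance of the form are polynomial conditions on $(\omega,\mu)$. So is \eqref{eq:modular}, since it amounts to linear equations on the coefficients of $Z(Rv)$. Thus $X$ is defined by countably many polynomial equations with rational coefficients. By Proposition \ref{prop:converse}, its points are exactly the holomorphic structures with the given character.

Let $W_K$ be the finite dimensional quotient of $W$ obtained by retaining only weights at most $K$. It carries an action of $G_K = \prod_{n=1}^K O(V_n)$. For $V \in X$ let $O_K(V) \subset W_K$ be the orbit of the image of $V$. By Lemma \ref{lem:trunc}, the stabiliser of this image is $\Aut(V)$, and
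\begin{align}\label{eq:orbit}
V \cong V' \quad \text{if and only if} \quad O_K(V) = O_K(V').
\end{align}

\begin{lem}\label{lem:contract}
The restriction to $X$ of a complete contraction of the tensors $\omega$ and $\mu$ is determined by $Z_g$ for some $g$.
\end{lem}
\begin{proof}
First we eliminate $\omega$. For $v \in Q_2$ we have $Rv = v-\frac1{12}(\omega,v)\vac$, and so
\[
Z(v) \in \tfrac1{12}(\omega,v)Z(\vac)+\CM_{2+c/2}.
\]
This holds also for $v = L_{-1}J$ with $J \in V_1$, because then $(\omega,v)=0$ and $o(v)=-J_0$ is skew, hence traceless. Since $Z(\vac) \notin \CM_{2+c/2}$, there are finitely many constants $\alpha_n$, depending only on the character, such that
\[
(\omega,v) = \sum_n \alpha_n\Tr_{V_n}o(v) \quad \text{for all } v \in V_2.
\]
So $\omega$ is a fixed linear combination of partial contractions of $\mu$.

Next define $\nu_{nij}$ by $\nu_{nij}(a,b,b')\vac = a_{(2n-1)}b_{(i+j-n-1)}b'$. By \eqref{eq:beta}, $\nu$ is obtained from $\mu$ by inserting $\beta$ in the first slot. The operator $\beta$ is itself given by $\nu_{nn0}$. By Section \ref{sec:va}, its inverse on $V_n$ is a fixed polynomial in $\beta$. It therefore suffices to treat complete contractions of $\nu$.

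Each operator $a_{(2n-1)}b_{(i+j-n-1)}b'_{(-1)}$ sends $\vac$ to $\nu_{nij}(a,b,b')\vac$. A product of values of $\nu$ is thus the vacuum expectation value of a product of modes, and hence a Laurent coefficient of a correlation function. In a complete contraction with $g$ edges, the arguments of positive weight are grouped into $g$ pairs, each summed over an orthonormal basis of some $V_n$. By locality, the result is a Laurent coefficient of one of the rational functions in $Z_g$, expanded in a suitable ordering of the points.
\end{proof}

\subsection{Closed orbits}{\ }

\begin{prop}\label{prop:closed}
For each $V \in X$, the orbit $O_K(V)$ is closed for all sufficiently large $K$.
\end{prop}
\begin{proof}
Let $B_K(V)$ be the boundary of $O_K(V)$, which is a closed set. We claim that truncation maps $B_{K+1}(V)$ into $B_K(V)$.

Let $p = \lim_i g_iV$ be a point in the closure of $O_{K+1}(V)$, and suppose that its truncation lies in $O_K(V)$. The orbit map $G_K \to O_K(V)$ has local sections. So, after multiplying the $g_i$ on the right by automorphisms of $V$, we may assume that they converge on $V_{\leq K}$. The space $V_{K+1}$ is spanned by products $a_{(k)}b$ with $a,b \in V_{\leq K}$. The vector $g_i(a_{(k)}b)$ is the product of $g_ia$ and $g_ib$ in the structure $g_iV$, and therefore converges. Hence the $g_i$ converge on $V_{K+1}$, necessarily to an orthogonal map, and $p \in O_{K+1}(V)$. This proves the claim.

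If the proposition fails for $V$, the claim shows that $B_K(V)$ is nonempty for every $K$. Choose such a $V$ with $\dim\Aut(V)$ maximal; this is possible because $\Aut(V) \subset G_{2N}$. By the claim and the Nullstellensatz, there is a point $V' \in W$ whose image lies in $B_K(V)$ for every $K$. Each equation of $X$ involves finitely many coordinates. For large $K$ it vanishes on $O_K(V)$, and so on $B_K(V)$. Hence $V' \in X$.

Orbits in the boundary have smaller dimension, so $\dim\Aut(V')>\dim\Aut(V)$. By maximality, $O_K(V')$ is closed for large $K$, and so $\Aut(V')$ is reductive. Proposition \ref{prop:inner} and \eqref{eq:faithful} now give
\[
\dim\Aut(V') = \dim V_1 \leq \dim\Aut(V),
\]
a contradiction.
\end{proof}

It follows that $\Aut(V)$ is always reductive. Part (4) of Theorem \ref{thm:structure} is now a consequence of Proposition \ref{prop:inner}.

\subsection{Proof of Theorem \ref{thm:main}}{\ }\label{sec:proof}

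The function $Z_1$ determines the character, and there are finitely many characters. So we may work with a single set $X$. List the complete contractions as $f_1,f_2,\ldots$, and suppose that all of them agree at $V,V' \in X$. For large $K$ the orbits $O_K(V)$ and $O_K(V')$ are closed and are not separated by any invariant. Hence they coincide, and $V \cong V'$ by \eqref{eq:orbit}.

We claim that finitely many of the $f_j$ suffice for this conclusion. The pairs in $W_{2N} \times W_{2N}$ which lie in different orbits form a constructible set. Write it as a finite union of sets of the form $\{p_1=\cdots=p_r=0,\ p \neq 0\}$. If the claim fails, then one of these sets contains, for every $j$, the image of a pair in $X \times X$ on which $f_1,\ldots,f_j$ agree. Consider the system consisting of the equations of $X \times X$, all the equations $f_j(V)=f_j(V')$, and the equations $p_1=\cdots=p_r=0$ and $up=1$, where $u$ is a new variable. Every finite subsystem has a solution, so the whole system has one. This gives non-isomorphic $V,V' \in X$ on which all the $f_j$ agree, contrary to the previous paragraph.

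By Lemma \ref{lem:contract}, finitely many contractions are determined by a single $Z_g$. We take for $g(c)$ the largest genus required by any of the characters. \qed

\subsection{Proof of Corollary \ref{cor:finite}}{\ }

Suppose that there are infinitely many isomorphism classes. By Section \ref{sec:proof}, some complete contraction $f$ takes infinitely many values on one of the sets $X$. Apply the Nullstellensatz to the equations of $X$ together with equations $u_P\,P(f)=1$, one for each nonzero $P \in \Q[t]$. We obtain a point of $X$ at which $f$ is transcendental. Both $X$ and $f$ are defined over $\Q$, so by applying automorphisms of $\C$ we see that $f$ takes every transcendental value. In particular there are uncountably many isomorphism classes. A unitary vertex operator algebra has a real form containing $\omega$, and so $f$ is real on it. The points at which $f$ is not real are therefore not unitary. \qed

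\begin{rem}
Theorem \ref{thm:main} reduces the conjectured uniqueness of the moonshine module $V^\natural$ \cite{FLM} to one identity, namely $Z_{g(24)}(V) = Z_{g(24)}(V^\natural)$ for holomorphic $V$ with $c=24$ and $V_1=0$. We have not proved this identity, and our argument gives no explicit value for $g(c)$. By \cite{GV} one must have $g(16) \geq 5$.
\end{rem}

\end{document}
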